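# Analytic classification of $q$-difference systems in several variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve Birkhoff's generalized Riemann problem for linear $q$-difference systems in any number $n$ of variables, for $|q|\neq1$, with no assumption on the singularities or the slopes. The category of rational systems is equivalent to an explicit category of filtered vector bundles on $(\mathbf C^*/q^{\mathbf Z})^n$, indexed by the cones of a fan. The same holds for germs of meromorphic systems. The proof goes through a slope filtration in which the slopes are quadratic forms, and a Birkhoff–Malgrange–Sibuya theorem in several variables. After a symplectic change of generators, the classification applies to every holonomic module over the quantum torus.

## 1. Introduction

### 1.1. The problem

#### 1.1.1. Birkhoff's problem in one variable

Birkhoff [Bi] asked for a complete set of invariants of a linear $q$-difference system, and for a proof that they can be prescribed at will. In one variable both questions are settled. The regular singular case is due to Birkhoff and Sauloy [Sau1], and the classification of pure modules to van der Put and Reversat [PR]. The irregular case rests on the slope filtration [Sau2] and on the local analytic classification of Ramis, Sauloy and Zhang [RSZ], extended to arbitrary slopes in [Sau3].

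The answer can be stated on the elliptic curve $E_q=\mathbf C^*/q^{\mathbf Z}$. A germ of system at $0$ amounts to a vector bundle on $E_q$ with a filtration whose graded pieces are semistable of increasing slopes. A rational system amounts to two such filtered bundles, at $0$ and $\infty$, and a meromorphic isomorphism between them, the connection matrix. This formulation is due to Kontsevich and Soibelman.

#### 1.1.2. The problem in several variables

Jackson integrals and the quantum Knizhnik–Zamolodchikov equations lead to compatible systems in $n$ variables. Their algebraic theory was developed by Sabbah [Sab1]. Connection matrices were computed for important families by Frenkel and Reshetikhin [FR], and Aomoto [Ao] considered the corresponding Riemann–Hilbert problem. In lectures related to their program [KS], Kontsevich and Soibelman have proposed that holonomic modules over the quantum torus should be classified by coherent sheaves on $E_q^n$, with Stokes data indexed by rational Lagrangian cones. To our knowledge, no general solution of the inverse problem has been published for $n\geq2$.

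Our main result, Theorem 5.2, is the following.

> *Rational $q$-difference systems in $n$ variables form a tensor category equivalent to the category of Birkhoff data. A Birkhoff datum assigns a vector bundle on $E_q^n$ to each cone of a complete fan. Each bundle has a filtration indexed by quadratic forms, with semi-homogeneous graded pieces. All the bundles have the same generic fibre, and two explicit conditions hold along each wall.*

No condition is needed along faces of higher codimension. With a fan subdividing the positive orthant, the same statement classifies germs of meromorphic systems at the origin. The proof does not use the one-variable classification, which it contains.

#### 1.1.3. Questions left aside

We do not consider $|q|=1$, and we give neither normal forms nor summation formulas. For holonomic modules, our description requires the choice of a generic symplectic basis. We do not study how it changes with this choice, and we do not compare it with the formulation by Fukaya categories that Kontsevich and Soibelman have in view.

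### 1.2. Contents of the paper

Section 2 defines Birkhoff data. Section 3 shows that, after a toric modification and a ramification, every system is formally a sum of pure systems at each fixed point of the torus (Theorem 3.1), and analytically a triangular one (Theorem 3.4). The formal statement is the counterpart of the theorem of Kedlaya and Mochizuki on connections [Ke, Mo], and we borrow from Kedlaya the use of a compact space of valuations. The analytic statement extends a lemma of Adams [Ad]. Filtrations indexed by a partially ordered set go back to Deligne; see [Sab2].

Section 4 classifies the triangular systems by filtered bundles (Theorem 4.4). This extends the $q$-Birkhoff–Malgrange–Sibuya theorem of [RSZ]. Section 5 proves the main theorem. The local models are glued by means of canonical lattices, an idea due to Malgrange [Ma] for connections.

Section 6 deals with holonomic modules. Section 7 gives an example and two consequences of the inverse problem. Every elliptic solution of the Yang–Baxter relations is the family of connection matrices of a rational system. Up to an automorphism of $\mathbf C$, the tensor category of rational systems does not depend on $q$.

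### 1.3. General notations

Replacing $q$ by $q^{-1}$ if necessary, we assume $|q|>1$, and we fix a logarithm of $q$. Put $T=(\mathbf C^*)^n$ and $\mathbf E=E_q^n$, and let $p:T\to\mathbf E$ be the projection. For $m\in\mathbf Z^n$, put $q^mz=(q^{m_1}z_1,\dots,q^{m_n}z_n)$ and $\sigma_mf(z)=f(q^mz)$. Thus $\sigma_mz^a=q^{\langle a,m\rangle}z^a$. The standard basis of $\mathbf Z^n$ is $e_1,\dots,e_n$. For a symmetric matrix $Q$ we write $Q(v)=\langle Qv,v\rangle$.

Two cases are treated together:

- the *global case*, where $K=\mathbf C(z_1,\dots,z_n)$ and $S=\mathbf R^n$;
- the *local case*, where $K$ is the fraction field of $\mathbf C\{z_1,\dots,z_n\}$ and $S=\mathbf R_{\geq0}^n$.

## 2. Modules, cones and Birkhoff data

### 2.1. $q$-difference modules

Let $R$ be a ring on which the $\sigma_m$ act. A *$q$-difference module* over $R$ is a free module of finite rank with a semi-linear action $(\Phi_m)$ of $\mathbf Z^n$. In a basis, $\Phi_mX=A_m^{-1}\sigma_mX$, where
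$$A_m\in\mathrm{GL}_r(R),\qquad A_{m+m'}=\sigma_m(A_{m'})A_m.\tag{2.1}$$
The fixed vectors are the solutions of the *system* $\sigma_mX=A_mX$.

For an integral symmetric matrix $Q$ and a character $\chi:\mathbf Z^n\to\mathbf C^*$, let $L_{Q,\chi}$ be the module of rank one given by
$$A_m=\chi(m)\,q^{Q(m)/2}z^{Qm}.$$
We call $Q$ its *slope*. Its holomorphic solutions form a line bundle $\mathcal L_{Q,\chi}$ on $\mathbf E$. The $\mathcal L_{0,\chi}$ exhaust $\mathrm{Pic}^0(\mathbf E)$. The numerical class of $\mathcal L_{Q,\chi}$ is additive in $Q$. If $Q(v)=\langle a,v\rangle^2$ with $a$ primitive, it is the class of a fibre of $z^a:\mathbf E\to E_q$.

*Ramification* of order $N$ replaces $z_i$ by $z_i^{1/N}$ and $q$ by $q^{1/N}$. It multiplies slopes by $N$. It replaces $\mathbf E$ by $\mathbf E_N=E_{q^{1/N}}^n$, an unramified Galois covering of $\mathbf E$ with group $\mu_N^n$.

### 2.2. Cones and corners

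A *cone* will always mean a cone $C\subset S$ generated by a basis $v_1,\dots,v_n$ of $\mathbf Z^n$. Let $x_1,\dots,x_n$ be the monomials whose exponents form the dual basis. They are coordinates on a chart $U_C=\mathbf C^n\supset T$, whose origin is the *corner* of $C$. Put
$$R_C=\mathbf C\{x\}[1/x_1\cdots x_n],\qquad \hat R_C=\mathbf C[[x]][1/x_1\cdots x_n].$$
If $C'\subset C$, then $R_C\subset R_{C'}$ and $\hat R_C\subset\hat R_{C'}$.

A *fan* is a finite regular fan with support $S$, and its cones are the maximal ones. A *wall* is a facet common to two cones. Finitely many fans and rational hyperplanes always have a common refinement. The charts of a fan glue to a smooth toric variety $X$, with boundary $\partial=X\setminus T$. It is compact in the global case, and a proper modification of $\mathbf C^n$ in the local case.

**Lemma 2.1.** *If $C'\subset C$, then $\hat R_C\cap R_{C'}=R_C$.*

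*Proof.* A power series in $x$ that converges absolutely at one point of $T$ converges near $x=0$. ∎

An *order* is a translation invariant total order $\prec$ on the group $\mathbf Z^n$ of exponents. In the local case we require the exponents of the $z_i$ to be positive. A cone is *adapted* to $\prec$ if the exponents of its coordinates $x_i$ are positive. Let $K_\prec$ and $\hat K_\prec$ be the unions of the rings $R_C$ and $\hat R_C$ over the adapted cones.

**Lemma 2.2.**

1. *Given finitely many adapted cones and finitely many exponents $a_j\succeq0$, some adapted cone lies in all of the former and makes all the $z^{a_j}$ holomorphic at its corner.*
2. *Every nonzero element of $\hat K_\prec$ is a monomial times a unit of $\mathbf C[[x]]$, for a suitable adapted cone. Hence $K\subset K_\prec\subset\hat K_\prec$ are fields, valued by the exponent of this monomial.*
3. *Suppose that an adapted cone $C_\prec$ is given for each order. Then there is a fan each of whose cones lies in some $C_\prec$.*

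*Proof.* (1) Finitely many positive exponents satisfy no nontrivial relation with nonnegative rational coefficients. So they are all positive on some $v\in\mathbf R^n$. Apply this to the facet normals of a fan, each taken with its positive sign: the cone containing $v$ is adapted. Thus every fan has an adapted cone. If $a\succ0$, an adapted cone lying on one side of $a^\perp$ lies on the side $\langle a,\cdot\rangle\geq0$. It now suffices to take a fan refining the hyperplanes $a_j^\perp$ and the facet hyperplanes of the given cones.

(2) By Dickson's lemma, a nonzero element of $\hat R_C$ has finitely many monomials of which all its other monomials are multiples. By (1), the smallest of them divides all the others on a smaller adapted cone.

(3) The orders form a closed subset of $\{\pm\}^{\mathbf Z^n\setminus0}$, and those to which a given cone is adapted form an open subset. By compactness, each order has an adapted cone among finitely many of the $C_\prec$. Take a fan refining their facet hyperplanes. Each cone of this fan is adapted to some lexicographic order, so it lies in one of these $C_\prec$ by the argument in (1). ∎

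When an order is fixed, *shrinking* a cone means replacing it by a smaller adapted cone.

### 2.3. Stokes bundles and Birkhoff data

Let $Q$ be a rational symmetric matrix. A vector bundle on $\mathbf E$ is *pure of slope $Q$* if its pullback to some $\mathbf E_N$ is a successive extension of line bundles $\mathcal L_{NQ,\chi}$. By Mukai [Mu], these are exactly the semi-homogeneous bundles for which $c_1/\mathrm{rank}$ is the class of $Q$. We use this last fact only in Corollary 7.3.

We write $Q\leq_CQ'$ if $Q(v)\leq Q'(v)$ for all $v\in C$. This partial order cannot in general be made total by subdividing, as the forms $0$ and $v_1^2-2v_2^2$ show.

**Definition 2.3.** A *Stokes bundle over $C$* is a vector bundle $\mathcal F$ on $\mathbf E$, with subbundles $\mathcal F_{\leq Q}$ indexed by the rational symmetric matrices, such that:

- locally on $\mathbf E$, there is a grading $\mathcal F=\bigoplus\mathcal G_Q$ with $\mathcal F_{\leq Q}=\bigoplus_{Q'\leq_CQ}\mathcal G_{Q'}$;
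- the bundle $\mathrm{gr}_Q\mathcal F=\mathcal F_{\leq Q}/\sum_{Q'<_CQ}\mathcal F_{\leq Q'}$ is pure of slope $Q$.

It is *unramified* if one can take $N=1$ for all its graded pieces.

For $v\in C\cap\mathbf Z^n$, the *$v$-filtration* of $\mathcal F$ is
$$\mathcal F_{v,\leq\mu}=\sum_{Q(v)\leq\mu}\mathcal F_{\leq Q}\qquad(\mu\in\mathbf Q).$$
One has $\mathcal F_{\leq Q}=\bigcap_v\mathcal F_{v,\leq Q(v)}$. Intersecting only over $v$ in a subcone defines the *restriction* of $\mathcal F$ to that subcone.

**Definition 2.4.** A *Birkhoff datum* consists of a finite dimensional vector space $V$ over the function field of $\mathbf E$, a fan, and for each cone $C$ a Stokes bundle $\mathcal F_C$ over $C$ with generic fibre $V$. For each wall $\rho=C\cap C'$, with primitive normal $a$, we require:

- **(W1)** $\mathcal F_C$ and $\mathcal F_{C'}$ coincide outside finitely many fibres of $z^a:\mathbf E\to E_q$;
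- **(W2)** for $v\in\rho\cap\mathbf Z^n$, their $v$-filtrations coincide on $V$.

We identify a datum with its restrictions to finer fans. A *morphism* is a linear map $V\to V'$ that, on a common fan, sends each $\mathcal F_C$ into $\mathcal F'_C$ and respects all the $v$-filtrations.

For $n=1$ the two conditions are empty, and we recover the data of 1.1.1.

## 3. The slope filtration

### 3.1. Formal case

Fix an order $\prec$.

**Theorem 3.1 (Formal decomposition).** *After a ramification, every $q$-difference module $M$ over $\hat K_\prec$ is a direct sum of modules $L_{Q,1}\otimes W_Q$, where the $W_Q$ are finite dimensional representations of $\mathbf Z^n$ over $\mathbf C$.*

*Proof.* We argue by induction on the rank $r$. We write $\mathfrak m$ for the maximal ideal of $\mathbf C[[x]]$, and $x^N$ for $(x_1\cdots x_n)^N$.

*One operator.* Let $\Phi=\Phi_{e_i}$. By the cyclic vector lemma, valid in characteristic $0$ for any automorphism of infinite order, there is a basis $u,\Phi u,\dots,\Phi^{r-1}u$. Write $\Phi^ru=\sum_{j<r}f_j\Phi^ju$, and let $a_i$ be the least of the $\mathrm{val}(f_j)/(r-j)$. After ramification it is integral.

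Put $\Psi_i=z^{-a_i}\Phi$. On a small cone, $\Psi_i$ preserves the $\mathbf C[[x]]$-module $\Lambda_i$ with basis $u,\Psi_iu,\dots,\Psi_i^{r-1}u$, and it is not nilpotent modulo $\mathfrak m$. Fitting's lemma in the quotients $\Lambda_i/\mathfrak m^k\Lambda_i$ gives a decomposition into submodules $\Lambda_i=\Lambda'\oplus\Lambda''$. Here $\Psi_i$ is bijective on $\Lambda'\neq0$ and topologically nilpotent on $\Lambda''$.

Take the cone so small that all the $\Phi_m$ preserve $\Lambda_i[1/x]$. Then $\Lambda''[1/x]$ is the set of vectors whose images under $\Psi_i^k$ tend to $0$ in some $x^{-N}\Lambda_i$. Likewise, $\Lambda'[1/x]$ is the set of vectors whose images under $\Psi_i^{-k}$, $k\geq0$, stay in some $x^{-N}\Lambda_i$. Each $\Phi_m$ commutes with $\Psi_i$ up to a constant, so it preserves both sets. If $\Lambda''\neq0$, the induction hypothesis applies. We may therefore assume $\Psi_i\Lambda_i=\Lambda_i$ for every $i$.

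*A common lattice.* After shrinking, there is $N$ with $\Lambda_j\subset x^{-N}\Lambda_i$ for all $i,j$. Hence all the modules $\Psi_1^{k_1}\cdots\Psi_n^{k_n}\Lambda_n$, $k\in\mathbf Z^n$, lie in $x^{-nN}\Lambda_1$. Their sum is finitely generated and stable under the $\Psi_i^{\pm1}$. It generates a free module over the valuation ring of $\hat K_\prec$. Shrinking again, we get a free $\mathbf C[[x]]$-module $\Lambda$ spanning $M$ on which all the $\Psi_i$ are bijective.

We have
$$q^{\langle a_j,e_i\rangle}\Psi_i\Psi_j=q^{\langle a_i,e_j\rangle}\Psi_j\Psi_i .$$
Taking determinants on $\Lambda/\mathfrak m\Lambda$ shows that the matrix $Q$ with columns $-a_i$ is symmetric. After tensoring with $L_{-Q,1}$, the $\Phi_m$ themselves preserve $\Lambda$.

*Reduction to constants.* Choose a basis of $\Lambda/\mathfrak m\Lambda$ made of generalized eigenvectors of $\mathbf Z^n$, with characters $\chi_j$. Lift it to a basis $(u_j)$ of $\Lambda$ having the same property in every $\Lambda/\mathfrak m^k\Lambda$. The vector $z^au_i$ has character $\chi_iq^{\langle a,\cdot\rangle}$. So $\Phi_mu_j$ is a constant combination of those $z^au_i$ for which $\chi_iq^{\langle a,\cdot\rangle}=\chi_j$. Multiply the $u_j$ by monomials so that characters related in this way become equal. The matrices of the $\Phi_m$ are then constant. ∎

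### 3.2. Analytic case

**Lemma 3.2.** *Let $M$ be a module over $R_C$ with $M\otimes\hat R_C=\bigoplus\hat M_Q$, where $\hat M_Q=L_{Q,1}\otimes W_Q$. Suppose that, at some interior point $w$ of $C$, the slope $Q$ takes a value strictly smaller than all the other slopes. Then the vectors of $W_Q$ lie in $M$.*

*Proof.* We may assume $Q=0$. Choose a cone $C'$ close to the ray through $w$, so that $C'\setminus0$ lies in the interior of $C$ and $\langle Q'u,u'\rangle\geq0$ for all $u,u'\in C'$ and all slopes $Q'$. Replace $w$ by an integral interior point of $C'$, and let $x'$ be the coordinates of $C'$.

Let $\hat F\in\mathrm{GL}_r(\hat R_C)$ be the matrix of a basis of $\bigoplus W_{Q'}$. In this basis, the matrix of $\Phi_{-w}$ has blocks $z^{Q'w}$ times a constant matrix. So it is polynomial in $x'$.

Each $x_i$ is divisible by $x_1'\cdots x_n'$. Hence a high enough truncation $F$ of $\hat F$ satisfies $F^{-1}\hat F\in\mathrm{GL}_r(\mathbf C[[x']])$, and then $F\in\mathrm{GL}_r(R_{C'})$. In the basis $F$ we have $\Phi_{-w}=B\sigma_{-w}$, where $B$ has entries in $R_{C'}\cap\mathbf C[[x']]=\mathbf C\{x'\}$. The coordinates of a basis of $W_0$ form a matrix $Y$ over $\mathbf C[[x']]$ satisfying
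$$Y=B\,\sigma_{-w}(Y)\,P$$
with $P$ constant.

Use the norm $\sum|c_a|\epsilon^{|a|}$ on series in $x'$, with $\epsilon$ so small that $B$ has finite norm. The operator $\sigma_{-w}$ multiplies each $x_i'$ by a number of modulus at most $|q|^{-1}$. For large $k$, the map $Z\mapsto B\sigma_{-w}(Z)P$ is therefore a contraction on series of order at least $k$, and also on their truncations of any degree. The part of $Y$ of order at least $k$ satisfies an equation $Z=B\sigma_{-w}(Z)P+H$, with $H$ of finite norm. This equation has a convergent solution and only one formal solution of order at least $k$. So $Y$ converges, and $FY$ has entries in $\hat R_C\cap R_{C'}=R_C$. ∎

**Definition 3.3.** A system over $R_C$ is *standard* if its matrices are upper triangular, its diagonal entries are those of modules $L_{Q_i,\chi_i}$, and its $(i,j)$ entries vanish unless $Q_i\leq_CQ_j$.

A standard system remains standard on a subcone, and after ramification.

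**Theorem 3.4 (Slope filtration).** *For every system $(A_m)$ over $K$ there are a fan and an integer $N$ with the following property. For each cone $C$, one has $A_m\in\mathrm{GL}_r(R_C)$, and after ramification of order $N$ the system is isomorphic over $R_C$ to a standard one.*

*Proof.* By Lemma 2.2(3), it suffices to find one such cone adapted to each order. Let $M$ be the module over $K_\prec$. After ramification, the decomposition $\bigoplus\hat M_Q$ of Theorem 3.1 is defined over some $\hat R_C$.

Let $w$ be an interior point of $C$, and let $s$ be the rank of $\hat M_{w,\leq\mu}=\bigoplus_{Q(w)\leq\mu}\hat M_Q$. In $\bigwedge^sM$, the slope of the line $\bigwedge^s\hat M_{w,\leq\mu}$ is strictly smaller at $w$ than all the other slopes. By Lemma 3.2, this line has a convergent generator. Hence $\hat M_{w,\leq\mu}$ is defined over $K_\prec$. So is
$$\bigcap_w\hat M_{w,\leq Q(w)}=\bigoplus_{Q'\leq_CQ}\hat M_{Q'}.$$
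Call $M_{\leq Q}\subset M$ the corresponding submodule.

The quotient of $M_{\leq Q}$ by $\sum_{Q'<_CQ}M_{\leq Q'}$ has the single formal slope $Q$. By Lemma 3.2, applied on a smaller cone, it is isomorphic to $L_{Q,1}\otimes W_Q$ over $K_\prec$. Choose bases of the $W_Q$ in which $\mathbf Z^n$ acts triangularly, lift them to the $M_{\leq Q}$, and number them compatibly with $\leq_C$. We obtain a basis of $M$ in which the system is standard on a small enough cone. ∎

## 4. The Birkhoff–Malgrange–Sibuya theorem at a corner

### 4.1. The bundle of a system and the growth of solutions

Let $(A_m)$ be a system over $R_C$. Choose a polydisc $\Delta$ around the corner, near whose closure the $A_{-v_i}^{\pm1}$ are meromorphic with poles only on $\partial$. The same then holds for all $A_{-k}^{\pm1}$ with $k\in C\cap\mathbf Z^n$. Put $\Delta^*=\Delta\cap T$.

The polydiscs $q^k\Delta$ exhaust $U_C$. On $q^k\Delta$, take the pullback of $\mathcal O(*\partial)^r$ by $z\mapsto q^{-k}z$, and glue these sheaves by the matrices of the system. We get a $\mathbf Z^n$-equivariant locally free $\mathcal O(*\partial)$-module $\mathcal M_C$ on $U_C$. Its restriction to $T$ is $p^*\mathcal F_C$, where $\mathcal F_C$ is the bundle of solutions holomorphic near the corner.

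Now suppose the system is standard. The frame just chosen on $q^k\Delta$ is called a *standard frame*; in it, the system is again standard with the same slopes. The basis vectors with $Q_i\leq_CQ$ span a subbundle $\mathcal F_{\leq Q}$. This makes $\mathcal F_C$ an unramified Stokes bundle.

**Lemma 4.1.** *For a standard system, the matrix*
$$A_{-k}(z)\cdot\mathrm{diag}\bigl(q^{-Q_j(k)/2}\bigr)$$
*and its inverse are $O(e^{c|k|})$ for some $c$, for $k\in C\cap\mathbf Z^n$, uniformly for $z$ in a compact subset of $\Delta^*$.*

*Proof.* Join $0$ to $k$ by a path with steps $v_i$ that stays within a bounded distance of the segment $[0,k]$. By (2.1), $A_{-k}(z)$ is a product of triangular matrices, one for each step.

Expand the $(i,j)$ entry of this product. It has polynomially many terms. Each term has fewer than $r$ off-diagonal factors, and each of these is $O(e^{c|k|})$. Between them come runs of diagonal factors with a fixed index $h$, where $Q_h\leq_CQ_j$. A run going from $tk+O(1)$ to $t'k+O(1)$, with $t\leq t'$, has modulus
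$$|q|^{(t'^2-t^2)Q_h(k)/2+O(|k|)}\leq|q|^{(t'^2-t^2)Q_j(k)/2+O(|k|)}.$$
So the entry is at most $|q|^{Q_j(k)/2+O(|k|)}$, which is the first bound. The determinant of the matrix in the statement has modulus $e^{O(|k|)}$, and Cramer's rule gives the second bound. ∎

In particular, for $v\in C\cap\mathbf Z^n$ the $v$-filtration is a filtration by growth:
$$\mathcal F_{v,\leq\mu}|_{p(z)}=\bigl\{X:\ \|A_{-kv}(z)X\|\leq|q|^{\mu k^2/2+O(k)}\text{ as }k\to+\infty\bigr\}.\tag{4.1}$$
This condition is the same in every frame of $\mathcal M_C$ near the limit of the points $q^{-kv}z$.

**Corollary 4.2.** *Consider standard systems over $R_C$ and $R_{C'}$, and a meromorphic map $G$ from the bundle of the first to the bundle of the second.*

1. *If $C=C'$ and $G$ is a morphism of Stokes bundles, then $G$ has entries in $R_C$.*
2. *Let $\rho=C\cap C'$ be a wall with primitive normal $a$. Write $U_C\cap U_{C'}=\mathbf C^{n-1}\times\mathbf C^*$, with last coordinate $y=z^a$. Suppose that $G$ is holomorphic near the fibre $y=y_0$ of $\mathbf E$ and respects the $v$-filtrations for $v\in\rho\cap\mathbf Z^n$. Then $G$ induces a morphism $\mathcal M_C\to\mathcal M_{C'}$ near $(0,y_0)$.*

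*Proof.* In case (1), put $\rho=C$. Use standard frames near the point considered. For $k\in\rho\cap\mathbf Z^n$ we have
$$G(q^{-k}z)=A'_{-k}(z)\,G(z)\,A_{-k}(z)^{-1}.$$
The entry $G_{ij}$ vanishes unless $Q'_i(k)\leq Q_j(k)$ for all such $k$. Lemma 4.1 gives $G(q^{-k}z)=O(e^{c|k|})$. This holds uniformly on a compact set whose translates cover the intersection of $T$ with a neighbourhood of the point. So $G$ has moderate growth along $\partial$, and Riemann's extension theorem applies. ∎

### 4.2. A comparison of cohomologies

Let $\mathcal O_C$ be the ring of germs at the corner of functions holomorphic on some $\Delta^*$, with no growth condition.

**Proposition 4.3.** *Let $L=L_{Q,\chi}$ with $Q\leq_C0$. For every $i$, the map*
$$H^i(\mathbf Z^n,R_C\otimes L)\to H^i(\mathbf Z^n,\mathcal O_C\otimes L)$$
*is bijective, and both spaces are isomorphic to $H^i(\mathbf E,\mathcal L_{Q,\chi})$.*

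*Proof.* Identify $C\cap\mathbf Z^n$ with $\mathbf N^n$. Let $\mathfrak D$ be the space of germs at the corner of distributions on $\Delta^*$, and $\mathfrak D^t$ the subspace of those that extend to $\Delta$. We use two classical descriptions of $\mathfrak D^t$. It is obtained from the germs of distributions at the corner by inverting $x_1\cdots x_n$. It also consists of the distributions that have finite order and at most exponential growth in logarithmic coordinates.

Write the Dolbeault complexes in terms of the invariant forms $d\bar x_i/\bar x_i$. With coefficients in $\mathfrak D^t$, we get a resolution of $R_C$, by localizing the Dolbeault–Grothendieck lemma. With coefficients in $\mathfrak D$, we get a resolution of $\mathcal O_C$, since $\Delta^*$ is Stein. It thus suffices to prove that $\mathfrak D^t\otimes L$ and $\mathfrak D\otimes L$ have no higher cohomology, and that the invariants of each are the distribution sections of $\mathcal L_{Q,\chi}$. We treat $\mathfrak D^t$. The same argument without estimates applies to $\mathfrak D$.

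Let $\Omega\subset T$ be a small ball. On $q^{-k}\Omega$, write a section of $L$ as $u_k$ times the solution equal to $1$ on $\Omega$, and view $u_k$ as a distribution on $\Omega$. The group $\mathbf Z^n$ acts by shifting $k$. That solution has modulus $|q|^{Q(k)/2+O(|k|)}$ on $q^{-k}\Omega$. So, for families supported in a fixed compact subset of $\Omega$, membership in $\mathfrak D^t\otimes L$ means
$$\|u_k\|\leq|q|^{-Q(k)/2}e^{c(1+|k|)}\qquad(k\in k_0+\mathbf N^n)\tag{4.2}$$
for some $k_0$, some $c$ and some Sobolev norm. Since $-Q\geq0$ on $C$, constant families satisfy (4.2). This proves the claim about invariants.

By a finite partition of unity on $\mathbf E$, the module $\mathfrak D^t\otimes L$ is a direct summand of a finite sum of modules of germs of such families. The Koszul complex of one of them is the direct limit over $k_0$ of the complexes of cubical cochains on $k_0+\mathbf R_{\geq0}^n$ that satisfy (4.2). We contract these complexes.

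Let $\eta$ be a smooth function supported in $(0,1)$, with integral $1$. On the line, send the cochain dual to the vertex $j$ to the function $\int_{t-j}^{t-j+1}\eta$, and the cochain dual to the edge $[j,j+1]$ to $\eta(t-j)\,dt$. Taking products gives a chain map $W$ from cochains to smooth forms. It is a right inverse of the map $I$ of integration over cubes. Let $H$ be the radial homotopy of the Poincaré lemma, centred at $k_0$. Then $IHW$ is a homotopy between the identity and evaluation at $k_0$.

On a cube near $k$, the norm of $IHW(u)$ is at most $O(1+|k|)$ times the largest norm of $u$ on the cubes within a bounded distance of the segment $[k_0,k]$. On these cubes $-Q\leq-Q(k)+O(1+|k|)$, because $-Q(tk)\leq-Q(k)$ for $0\leq t\leq1$. Hence $IHW$ preserves (4.2). ∎

### 4.3. The classification at a corner

**Theorem 4.4 ($q$-Birkhoff–Malgrange–Sibuya theorem).** *The functor $(A_m)\mapsto\mathcal F_C$ is an equivalence from standard systems over $R_C$ to unramified Stokes bundles over $C$.*

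*Proof.* Morphisms over $R_C$ respect the filtrations, by (4.1). Corollary 4.2(1) gives full faithfulness.

Let $\mathcal F$ be an unramified Stokes bundle. Since $T$ is Stein, the maps $p^*\mathcal F_{\leq Q}\to p^*\mathrm{gr}_Q\mathcal F$ have holomorphic sections, and the flags of the graded pieces split over $T$. So $\mathcal F$ comes from a system of standard shape whose off-diagonal entries $a^{ij}_m$ are holomorphic on $T$. We bring these into $R_C$ by induction on $j-i$.

Suppose that all entries closer to the diagonal than $(i,j)$ lie in $R_C$. We may assume $Q_i\leq_CQ_j$, since otherwise $a_m^{ij}=0$. By (2.1), the map $m\mapsto a_m^{ij}/a_m^{ii}$ is a $1$-cocycle with values in
$$(\mathcal O_C/R_C)\otimes L_{Q_i-Q_j,\,\chi_i/\chi_j}.$$
This module has no cohomology, by Proposition 4.3. The gauge transformation $I+fE_{ij}$, with $f\in\mathcal O_C$, adds the coboundary of $f$ to the cocycle. So a suitable $f$ brings the $(i,j)$ entries into $R_C$. The transformation preserves the standard shape and the filtered bundle, and the only other entries it changes are further from the diagonal. ∎

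## 5. The Riemann–Hilbert–Birkhoff correspondence

### 5.1. The Birkhoff datum of a module

Let $M$ be a $q$-difference module over $K$, with matrices $A_m$. Let $V$ be its space of solutions meromorphic on $T$; in the local case, take germs at $0$ of such solutions. Let $f$ be a common denominator of the $A_{e_i}^{\pm1}$. Choose a fan as in Theorem 3.4, so fine that $f$ is a monomial times a unit at each corner.

For each cone, 4.1 provides a bundle $\mathcal F_C$. A solution meromorphic on some $\Delta^*$ extends to an element of $V$ by the functional equation. So the generic fibre of $\mathcal F_C$ is $V$. After ramification, $\mathcal F_C$ becomes a Stokes bundle. Its filtrations are given by (4.1), so they descend to $\mathbf E$ and make $\mathcal F_C$ itself a Stokes bundle.

**Proposition 5.1.** *These objects form a Birkhoff datum $\mathcal B(M)$, and $\mathcal B$ is a tensor functor.*

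*Proof.* Let $\rho=C\cap C'$ be a wall, with coordinates $(x_1,\dots,x_{n-1},y)$ as in Corollary 4.2. Near the curve $x=0$, the function $f$ is a monomial times a holomorphic function $g$, and $g(0,y)$ is a nonzero polynomial.

Suppose that $y_0q^{\mathbf Z}$ contains none of its zeros. Then, near each point $(0,y_0q^j)$, every $A_m^{\pm1}$ has poles only on $\partial$. Hence $\mathcal M_C$ and $\mathcal M_{C'}$ both coincide with $\mathcal O(*\partial)^r$ near $(0,y_0)$. The intersection of $T$ with any neighbourhood of this point projects onto a neighbourhood of the whole fibre $y=y_0$ of $\mathbf E$. This gives (W1). Formula (4.1), read near $(0,y_0)$, gives (W2).

The matrix of a morphism of modules has entries in every $R_C$, for a fine enough fan. It therefore induces maps of bundles, and these respect (4.1). In particular, $\mathcal B(M)$ does not depend on the choices made. Finally, a tensor product of standard systems is standard, and the slopes add. ∎

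### 5.2. The main theorem

**Theorem 5.2.** *In the global case and in the local case, $\mathcal B$ is an equivalence from the category of $q$-difference modules over $K$ to the category of Birkhoff data.*

*Proof of full faithfulness.* A morphism $\mathcal B(M)\to\mathcal B(M')$ is a matrix $G$, meromorphic on $T$ (near $0$, in the local case), which intertwines the two systems. After ramification, it is meromorphic at each corner by Corollary 4.2(1). Every point of $X$ can be brought close to a corner by the group $\mathbf Z^n$. So the functional equation shows that $G$ is meromorphic on $X$ in the global case, and near the fibre of $X$ over $0$ in the local case. Its entries thus lie in the ramified field. They are invariant under $\mu_N^n$, so they lie in $K$. Faithfulness is clear. ∎

### 5.3. The inverse problem

It remains to realize a given datum $(V,(\mathcal F_C))$. In the first four steps we assume all the $\mathcal F_C$ unramified.

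By (W1), the bundles $\mathcal F_C$ differ only along finitely many prime divisors of $\mathbf E$. Each of these is a fibre of some $z^a$, with $a$ primitive and determined up to sign. We refine the fan so that each of the corresponding hyperplanes $a^\perp$ cuts no cone in its interior. Theorem 4.4 gives a standard system for each cone, and hence a sheaf $\mathcal M_C$ on $U_C$ extending $p^*\mathcal F_C$.

#### Step 1. Meromorphic gluing

The space $V$ identifies the $\mathcal M_C$ meromorphically over $T$. We claim that these identifications are meromorphic on the whole of $U_C\cap U_{C'}$.

Suppose first that $C\cap C'$ is a wall. By (W1), (W2) and Corollary 4.2(2), the identification is an isomorphism $\mathcal M_C\simeq\mathcal M_{C'}$ near $(0,y_0)$, for $y_0$ outside finitely many $q$-spirals. By equivariance, the same holds at every point where $y$ lies outside these spirals. The remaining points of $\partial$ form an analytic subset of codimension $2$ in $U_C\cap U_{C'}$, and meromorphic functions extend across such a set.

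In general, join $C$ to $C'$ by a chain of adjacent cones that all contain $C\cap C'$. The claim follows.

We obtain an equivariant sheaf $\mathcal N$ on $X$, locally free of rank $r$ over the sheaf of meromorphic functions. To produce global sections, we construct a coherent subsheaf of $\mathcal N$. A local meromorphic frame defines a *lattice* along a prime divisor $Z$: the sections whose coordinates have no pole along $Z$. We shall prescribe a lattice along each prime divisor.

#### Step 2. Lattices along the divisors of the torus

Along a divisor of $T$ where all the $p^*\mathcal F_C$ agree, we take their common lattice.

Let $Z\subset\mathbf E$ be one of the other divisors, a fibre of $z^a$. Two cones in the half-space $\langle a,\cdot\rangle\geq0$ can be joined by crossing only walls that are not contained in $a^\perp$. By (W1), all these cones define the same lattice $\Lambda^+$ along $Z$. The cones of the other half-space likewise define a lattice $\Lambda^-$. The components of $p^{-1}(Z)$ have equations $z^a=c$. We prescribe $\Lambda^+$ if $|c|\leq1$, and $\Lambda^-$ if $|c|>1$.

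Let $C$ be a cone in the positive half-space, so that $z^a$ is holomorphic on $U_C$. Our prescription can differ from $\mathcal M_C$ only along the hypersurfaces $z^a=c$ with $|c|>1$. These are smooth and locally finite in $U_C$. A point of one of them lies in the torus orbit of a face contained in $a^\perp$. This face also belongs to a cone $C'$ in the negative half-space. So the point lies in $U_{C'}$, and a frame of $\mathcal M_{C'}$ defines the prescribed lattice near it. The situation is symmetric for cones in the negative half-space.

#### Step 3. Canonical lattices along the boundary

Let $D$ be the boundary divisor attached to a primitive generator $v$ of a ray of the fan. Take a cone $C$ with $v_1=v$, so that $D$ has equation $x_1=0$ in $U_C$. Take a polydisc on which $\mathcal M_C$ has a standard frame, and let $\mathbf k$ be the field of meromorphic functions on its intersection with $D$.

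Expansion in powers of $x_1$ gives a vector space $\hat{\mathcal N}$ over $\mathbf k((x_1))$. The operator $\Phi_v$ acts on it and is $\mathbf k$-linear. The matrix $A_v$ is triangular, with diagonal entries of the form $\lambda z^b$. Multiplying the basis vectors by powers of $x_1$, we arrange that $1\leq|\lambda|<|q|$.

For two distinct pairs $(\lambda,b)$ and $(\lambda',b')$ normalized in this way, the operator
$$(\lambda/\lambda')\,z^{b-b'}\sigma_v-1$$
is bijective on $\mathbf k((x_1))$. If $\langle b-b',v\rangle\neq0$, it is inverted by a geometric series. Otherwise it multiplies $x_1^j$ by $(\lambda/\lambda')z^{b-b'}q^j-1$, a nonzero element of $\mathbf k$. For equal pairs the operator is $\sigma_v-1$. Its kernel is $\mathbf k$, and $\mathbf k$ is a complement to its image.

Triangular elimination therefore gives
$$\hat{\mathcal N}=\bigoplus_{(\lambda,b)}W_{\lambda,b}\otimes_{\mathbf k}\mathbf k((x_1)),$$
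where $W_{\lambda,b}$ is the space of vectors killed by a power of $\lambda z^b\Phi_v-1$. We prescribe along $D$ the $\mathbf k[[x_1]]$-span of the $W_{\lambda,b}$.

Truncating a basis of this span at a high enough order gives another basis of it. The truncated basis is a frame of $\mathcal N$ meromorphic on the whole polydisc. The definition of the lattice involves only $\Phi_v$ and the monomials $z^b$, and it commutes with extension of $\mathbf k$. By Step 1, two charts give isomorphic equivariant modules near a general point of $D$. So they prescribe the same lattice.

#### Step 4. Algebraization

Let $\mathcal G\subset\mathcal N$ be the sheaf of sections that lie in all the prescribed lattices. We show that it is coherent.

Near a point of $U_C$, use a standard frame. By Steps 2 and 3, the prescribed lattices are those of this frame, except along finitely many smooth divisors $f_i=0$. Along each of these, the prescribed lattice comes from another meromorphic frame. Hence $\mathcal G$ is contained in $(\prod f_i)^{-d}\mathcal O^r$ for some $d$. Clear the denominators in the change of frame. The condition along $f_i=0$ then says that a certain holomorphic matrix sends the vector of numerators to $0$ modulo a power of $f_i$. So $\mathcal G$ is locally the kernel of a morphism of coherent sheaves. It has generic rank $r$.

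In the global case, $\mathcal G$ is algebraic by GAGA. The global sections of $\mathcal N$ therefore form a $K$-vector space $M$ of dimension $r$, which spans $\mathcal N$. In the local case, the direct image of $\mathcal G$ on $\mathbf C^n$ is coherent by Grauert's theorem. The same conclusion then holds for the space $M$ of germs of sections of $\mathcal N$ along the fibre over $0$.

The group $\mathbf Z^n$ acts on $\mathcal N$, so $M$ is a $q$-difference module. Its space of solutions is $V$. At each corner, a basis of $M$ is related to the standard frame by an invertible meromorphic matrix. By Lemma 2.2, this matrix lies in $\mathrm{GL}_r(R_{C'})$ for the cones $C'$ of a finer fan. Hence $\mathcal B(M)$ is the given datum.

#### Step 5. Descent

For an arbitrary datum, the pullback to some $\mathbf E_N$ is unramified. It is therefore $\mathcal B(M')$ for a module $M'$ over the ramified field $K'$. The group $\mu_N^n$ commutes with the $\sigma_m$, fixes the corners, and acts on the pulled back datum. By full faithfulness, it acts semi-linearly on $M'$. Galois descent gives $M'=M\otimes_KK'$. The datum $\mathcal B(M)$ and the given one have equivariantly isomorphic pullbacks, so they are isomorphic. This completes the proof of Theorem 5.2. ∎

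## 6. Holonomic modules over the quantum torus

Let $\mathcal D$ be the algebra generated by $\mathbf C[z^{\pm1}]$ and the $\sigma_m$. Its monomials $z^a\sigma_m$ are indexed by the symplectic lattice $\mathbf Z^{2n}$. Every element of $\mathrm{Sp}_{2n}(\mathbf Z)$ lifts to an automorphism of $\mathcal D$ that permutes the monomials up to scalars.

A $\mathcal D$-module is *holonomic* if it is finitely generated and has Gelfand–Kirillov dimension at most $n$. We call it *nonsingular* if it is finitely generated over $\mathbf C[z^{\pm1}]$. Nonsingular modules are holonomic, and they are stable under submodules, quotients and extensions.

**Theorem 6.1.** *The functor $\mathcal B$ induces an equivalence between nonsingular $\mathcal D$-modules and global Birkhoff data in which all the $\mathcal F_C$ are the same vector bundle.*

*Proof.* The torus has no proper nonempty Zariski closed subset invariant under $q^{\mathbf Z^n}$. So a nonsingular module is locally free, and a morphism over $K$ between two such modules has no poles on $T$. They thus form a full subcategory of the modules over $K$.

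A $K$-basis of a nonsingular module is a frame of it near each corner of a fine fan. So every $\mathcal F_C$ is the quotient by $\mathbf Z^n$ of the associated analytic bundle on $T$.

Conversely, suppose that all the $\mathcal F_C$ equal $\mathcal F$. In the unramified case, Step 4 gives $\mathcal G|_T=p^*\mathcal F$. The elements of $M$ that are holomorphic sections of $p^*\mathcal F$ are the algebraic sections of $\mathcal G$ over $T$. They form a nonsingular module spanning $M$. In general, apply this after ramification and take $\mu_N^n$-invariants. ∎

The next proposition reduces all holonomic modules to this case. Its method is that of Bieri–Strebel [BS] and Brookes–Groves [BG]. We include the argument.

**Proposition 6.2.** *Finitely many holonomic modules always become nonsingular after twisting by one suitable element of $\mathrm{Sp}_{2n}(\mathbf Z)$.*

*Proof.* Let $u$ run through a finite set of generators of the modules. Let $J$ run through the subsets with $n+1$ elements of $\{z_1,\dots,z_n,\sigma_{e_1},\dots,\sigma_{e_n}\}$. By the bound on the dimension, $u$ is killed by a nonzero polynomial $f_{u,J}$ in the elements of $J$. Let $\Xi\subset\mathbf Z^{2n}$ be the finite set of nonzero differences between two exponents of one of these polynomials.

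Every $n$-dimensional subspace of $\mathbf Q^{2n}$ has a Lagrangian complement, as one sees in a symplectic basis adapted to it. The Lagrangian Grassmannian is irreducible and has dense rational points. So there is a rational Lagrangian $B$ complementary to all the $n$-dimensional subspaces spanned by elements of $\Xi$. After a symplectic change of generators, $B$ is the space of exponents of the $z^a$.

Fix $u$, and let $\xi\neq0$ be a real linear form vanishing on $B$. We claim that $\xi$ has a unique minimum on the exponents of some $f_{u,J}$. Otherwise, the span of the elements of $\Xi$ killed by $\xi$ would meet each of the original coordinate subspaces of dimension $n+1$. It would then have dimension at least $n$ and contain a complement of $B$, which would force $\xi=0$.

Apply this to the forms $\xi(a,s)=-\langle m,s\rangle$, and use compactness of the unit sphere. For every $m\neq0$ we obtain a relation
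$$\sigma_mu\in\sum_s\mathbf C[z^{\pm1}]\,\sigma_{m+s}u,$$
where $s$ lies in a fixed finite set and $\langle m,s\rangle\leq-\epsilon|m|$ for a fixed $\epsilon>0$. For large $|m|$, this implies $|m+s|<|m|$. By induction, finitely many $\sigma_mu$ generate $\mathcal Du$ over $\mathbf C[z^{\pm1}]$. ∎

Thus any finite family of holonomic modules, with all its morphisms, subquotients and extensions, is described by vector bundles on $E_q^n$ carrying a filtration for each cone. The graph of a slope $Q$ over a cone $C$ is a rational Lagrangian cone in $\mathbf R^{2n}$, in agreement with the prediction of Kontsevich and Soibelman.

## 7. Examples and consequences

### 7.1. A Tshakaloff series in two variables

By Proposition 4.3, if $Q\leq_C0$, the extensions of the trivial module by $L_{Q,\chi}$ over $R_C$ are classified by $H^1(\mathbf E,\mathcal L_{Q,\chi})$. Suppose $Q$ is nondegenerate. By the index theorem for line bundles on abelian varieties, this space has dimension $|\det Q|$ if $Q$ has exactly one negative eigenvalue, and is zero otherwise. For $n=1$, this is the dimension formula of [RSZ] for two modules of rank one.

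**Example 7.1.** The divergent series $\hat f=\sum_{i,j\geq0}q^{ij}z_1^iz_2^j$ satisfies
$$\hat f-z_2\sigma_{e_1}\hat f=\frac1{1-z_1},\qquad \hat f-z_1\sigma_{e_2}\hat f=\frac1{1-z_2}.$$
The vector $(\hat f,1)$ solves a rational system which is standard on the positive quadrant, with slopes $-2v_1v_2$ and $0$. The extension space has dimension one. Since $\hat f$ is the only formal solution of these two equations, the system represents a nonzero class.

### 7.2. Connection matrices and the Yang–Baxter relations

**Corollary 7.2.** *Fix a complete fan. For each pair of adjacent cones, let $P_{CC'}=P_{C'C}^{-1}$ be an invertible $r\times r$ matrix of elliptic functions of $z^a$, where $a$ is the primitive normal of the wall. Assume that the product of these matrices around each face of codimension $2$ is the identity.*

*Then there is a rational system with fundamental solutions $Y_C$, meromorphic on $U_C$, such that $Y_{C'}=Y_CP_{CC'}$. It is unique up to rational gauge transformation.*

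*Proof.* The hypothesis makes the product along a chain of adjacent cones depend only on its two ends. So the $P_{CC'}$ identify the generic fibres of trivial bundles $\mathcal F_C=\mathcal O^r$ of slope $0$, and (W1) and (W2) hold. The construction of 5.3 applies with trivial standard systems, and it gives the $Y_C$. They are meromorphic on a proper modification of $U_C$, hence on $U_C$. For two solutions of the problem, the matrix $Y_C'Y_C^{-1}$ does not depend on $C$, so it is rational. ∎

For the fan of Weyl chambers of a symmetric group, the hypotheses are the unitarity, commutation and Yang–Baxter relations. Frenkel and Reshetikhin [FR] obtained solutions of such relations as connection matrices. The corollary goes in the opposite direction, for every solution with elliptic entries.

### 7.3. The dependence on $q$

Let $\mathcal C_n(q)$ be the tensor category of $q$-difference modules over $\mathbf C(z_1,\dots,z_n)$.

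**Corollary 7.3.** *Let $|q|,|q'|>1$.*

1. *If $E_q\simeq E_{q'}$, then $\mathcal C_n(q)$ and $\mathcal C_n(q')$ are equivalent as $\mathbf C$-linear tensor categories.*
2. *In all cases, there is a tensor equivalence between them that is semi-linear for some automorphism of $\mathbf C$.*

*Proof.* By GAGA on $\mathbf E$ and Mukai's description of pure bundles, the definition of Birkhoff data involves only the algebraic group $E_q$. Theorem 5.2 then gives (1). It also gives a semi-linear equivalence whenever an automorphism of $\mathbf C$ sends $j(E_q)$ to $j(E_{q'})$. Such an equivalence exists as well whenever an automorphism sends $q$ to $q'$: apply it to the coefficients of the systems.

Choose $q_0$ such that $q_0$ and $j(E_{q_0})$ are both transcendental. By the theorem of Barré-Sirieix, Diaz, Gramain and Philibert [BDGP], the numbers $q$ and $j(E_q)$ are never both algebraic. So one of the two constructions relates $\mathcal C_n(q)$ to $\mathcal C_n(q_0)$. The same is true for $q'$, and (2) follows. ∎
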